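\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\mc}[1]{\mathcal{#1}}
\def\co{\colon\thinspace}
\def\Z{\mathbb{Z}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dom}{\operatorname{dom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Model geometries and free hierarchies]{Model geometries, free hierarchies, and virtual specialness of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a hyperbolic group can be cut down to finite groups along virtually free quasi-convex subgroups. We prove that the same is true of every group sharing a model geometry with it, so that every such group is virtually special. The proof turns invariant random walls into periodic ones.
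\end{abstract}

\maketitle

\tableofcontents

A \emph{model geometry} for a group is a proper geodesic metric space on which the group acts properly and cocompactly by isometries. A hyperbolic group is \emph{virtually special} if it has a finite index subgroup which is the fundamental group of a compact special cube complex. By Agol's theorem \cite{agol}, these are exactly the hyperbolic groups which have a CAT(0) cube complex as a model geometry. They are linear over $\Z$, and their quasi-convex subgroups are separable \cite{hw}.

It is not known whether virtual specialness is a quasi-isometry invariant of hyperbolic groups. It is not even known whether it passes between two hyperbolic groups with a common model geometry. We answer the second question, for arbitrary model geometries, when the virtually special group belongs to the following class. (Finite groups count as virtually free.)

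\begin{definition}
Let $\mc{F}_0$ be the class of finite groups. A hyperbolic group belongs to $\mc{F}_{n+1}$ if it has a finite index subgroup which either belongs to $\mc{F}_n$, or splits as $A\ast_E B$ or $A\ast_E$ with $A,B\in\mc{F}_n$ and with $E$ virtually free and quasi-convex. A group has a \emph{free hierarchy} if it belongs to some $\mc{F}_n$.
\end{definition}

Groups with a free hierarchy are virtually special, by a theorem of Wise \cite{wise:hierarchy}.

\begin{theorem}\label{t:main}
Let $\Gamma$ have a free hierarchy, and let $M$ be a model geometry for $\Gamma$. If a finitely generated group $\Lambda$ acts isometrically on $M$, and the orbit map is a quasi-isometric embedding, then $\Lambda$ has a free hierarchy.

In particular, every group which shares a model geometry with $\Gamma$ has a free hierarchy, and is virtually special.
\end{theorem}

\begin{corollary}\label{c:examples}
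Let $\Gamma$ be one of the following:
\begin{enumerate}
\item a hyperbolic group acting properly and cocompactly on a CAT(0) square complex;
\item a finitely presented $C'(1/6)$ group;
\item a random group at density less than $1/6$ (with overwhelming probability);
\item a hyperbolic group which splits as a finite graph of virtually free groups with quasi-convex edge groups.
\end{enumerate}
Then every group which shares a model geometry with $\Gamma$ is virtually special, and so is linear and residually finite.
\end{corollary}

\begin{remark}
Hyperbolicity is needed in Corollary \ref{c:examples}(1), since the simple groups of Burger and Mozes \cite{bm} share a model geometry with $F_2\times F_2$. Fournier-Facio and Genevois \cite{ffg} show that, among all groups, proper actions on cube complexes are not preserved by quasi-isometry. The conclusion is not automatic for hyperbolic groups either. There are hyperbolic groups which are not residually finite \cite{openai}, and two-dimensional ones which are not even sofic \cite{st}.

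The closest positive results restrict either the model geometry or the edge groups. Agol's theorem applies when the model geometry is itself a cube complex. For $\mathbb{H}^3$ the question was settled by Kahn--Markovic \cite{km}, Bergeron--Wise \cite{bw} and Agol. Splittings over finite and two-ended subgroups are visible in the boundary of a hyperbolic group (see Bowditch \cite{bowditch}), and Shepherd and Woodhouse \cite{sw} prove quasi-isometric rigidity for many graphs of virtually free groups with two-ended edge groups. A splitting over a non-abelian free group need not be canonical, and Theorem \ref{t:main} does not assume that the isometries of $M$ respect it.

We do \emph{not} settle the quasi-isometry question, even for groups with a free hierarchy, and we do not treat general edge groups. Section \ref{s:conclusion} explains what is missing.
\end{remark}

In the setting of Theorem \ref{t:main}, the group $\Lambda$ does not act on the Bass--Serre tree of a splitting of $\Gamma$. However, if we move $\Gamma$ by a random isometry of $M$, then its edge spaces cut $\Lambda$ along a $\Lambda$-invariant random family of walls, each carried by a tree. A counting argument due to Bowen \cite{bowen} replaces such random trees by periodic ones which look the same up to a fixed radius. This gives an action of $\Lambda$ on a cube complex.

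The difficulty is that a geodesic may follow a wall for much longer than that radius before crossing it, so the periodic walls need not reproduce the splitting. We show that if a subgroup with connected boundary crosses a wall at all, then it crosses quickly somewhere. The one-ended pieces of $\Lambda$ left uncut by the periodic walls are therefore confined to random vertex spaces of $\Gamma$. These pieces need not act on model geometries of the vertex groups, so the induction requires a more flexible relation between groups. It is a one-sided form of the measured couplings used by Shalom \cite{shalom}.

\begin{definition}\label{d:measured}
Let $\Lambda$ and $\Gamma$ be finitely generated groups with word metrics. A \emph{measured embedding} of $\Lambda$ in $\Gamma$ consists of a measure preserving action of $\Lambda$ on a standard probability space $(\Omega,\mu)$ and a measurable map $c\co\Lambda\times\Omega\to\Gamma$ such that, for some $K\geq 1$ and all $\lambda,\lambda',\omega$,
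\[
c(\lambda\lambda',\omega)=c(\lambda,\lambda'\omega)\,c(\lambda',\omega)
\quad\text{and}\quad
|\lambda|/K-K\leq |c(\lambda,\omega)|\leq K|\lambda| .
\]
\end{definition}

Put $f_\omega(x)=c(x^{-1},\omega)^{-1}$. Since $f_\omega(x)^{-1}f_\omega(y)=c(x^{-1}y,y^{-1}\omega)$, each $f_\omega\co\Lambda\to\Gamma$ is a $K$-lipschitz $(K,K)$-quasi-isometric embedding. Thus $\Lambda$ is hyperbolic if $\Gamma$ is. We also have $f_\omega(1)=1$ and
\begin{equation}\label{equivariance}
f_{\lambda\omega}(\lambda x)=c(\lambda,\omega)f_\omega(x).
\end{equation}

\begin{theorem}\label{t:measured}
If $\Lambda$ has a measured embedding in a group with a free hierarchy, then $\Lambda$ has a free hierarchy.
\end{theorem}

The inductive step is supplied by the next theorem, whose proof takes up most of the paper.

\begin{theorem}\label{t:technical}
Let $\Gamma$ be a hyperbolic group which splits as an amalgam or HNN extension over a virtually free quasi-convex subgroup $E$. Suppose that $\Lambda$ has a measured embedding in $\Gamma$. Then $\Lambda$ acts cocompactly on a CAT(0) cube complex $X$ so that
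\begin{enumerate}
\item hyperplane stabilizers are virtually free and quasi-convex; and
\item every one-ended quasi-convex subgroup of $\Lambda$ which fixes a vertex of $X$ has a measured embedding in a vertex group of the splitting.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:measured} from Theorem \ref{t:technical}]
Let $c$ be a measured embedding of $\Lambda$ in $\Gamma\in\mc{F}_n$. We argue by induction on $n$. If $n=0$ then $\Lambda$ is finite.

We may replace $\Gamma$ by any finite index subgroup $\Gamma'$. To see this, let $\Lambda$ act on $\Omega\times\Gamma/\Gamma'$ by $\lambda(\omega,y)=(\lambda\omega,c(\lambda,\omega)y)$, and choose a section $t\co\Gamma/\Gamma'\to\Gamma$. Then $t(c(\lambda,\omega)y)^{-1}c(\lambda,\omega)t(y)$ is a measured embedding in $\Gamma'$. So we may assume that $\Gamma$ splits as in Theorem \ref{t:technical}, with vertex groups in $\mc{F}_{n-1}$. Let $X$ be the resulting cube complex.

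Let $V<\Lambda$ be a quasi-convex subgroup fixing a vertex of $X$. By Dunwoody's theorem \cite{dunwoody}, $V$ is a finite graph of groups with finite edge groups, whose vertex groups are finite or one-ended. These vertex groups are quasi-convex, so they have free hierarchies by Theorem \ref{t:technical}(2) and induction. Hence $V$ has a free hierarchy (Lemma \ref{l:graph}). Proposition \ref{p:cubes} now shows that $\Lambda$ has one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} from Theorem \ref{t:measured}]
The group $\Gamma$ is residually finite, so some finite index subgroup $\Gamma'$ acts faithfully on $M$. It is a uniform lattice in the locally compact group $G=\operatorname{Isom}(M)$, so $\Omega=G/\Gamma'$ has a $G$-invariant probability measure. Choose a Borel section $s\co\Omega\to G$ with relatively compact image, and put
\[ c(\lambda,\omega)=s(\lambda\omega)^{-1}\lambda\, s(\omega)\in\Gamma'. \]
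For a base point $o\in M$, the distances $d(o,c(\lambda,\omega)o)$ and $d(o,\lambda o)$ differ by at most $2\sup_\omega d(o,s(\omega)o)$. The orbit maps of $\Lambda$ and of $\Gamma$ are quasi-isometric embeddings, so $c$ is a measured embedding of $\Lambda$ in $\Gamma$.
\end{proof}

Section \ref{s:cubes} proves the two facts about hierarchies quoted above, together with Corollary \ref{c:examples}. Sections \ref{s:walls}--\ref{s:proof} prove Theorem \ref{t:technical}.

\section{Cube complexes with virtually free hyperplane stabilizers}\label{s:cubes}

We use two standard facts about hyperbolic groups. The intersection of two quasi-convex subgroups is quasi-convex. In a splitting as a finite graph of groups with quasi-convex edge groups, the vertex groups are quasi-convex \cite[Proposition 1.2]{bowditch}.

\begin{lemma}\label{l:graph}
Suppose a hyperbolic group splits as a finite graph of groups whose edge groups are virtually free and quasi-convex, and whose vertex groups have free hierarchies. Then it has a free hierarchy.
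\end{lemma}
\begin{proof}
Use induction on the number of edges. Collapsing all edges but one gives an amalgam or HNN extension. Its vertex groups are quasi-convex, and they satisfy the hypothesis with fewer edges.
\end{proof}

We also need the following theorem of Groves and Manning.

\begin{theorem}\label{t:gm}\cite[Theorems A and D]{gm}
Let a hyperbolic group $\Lambda$ act cocompactly on a CAT(0) cube complex with quasi-convex hyperplane stabilizers. Then all cell stabilizers are quasi-convex. If the cell stabilizers are also virtually special, then $\Lambda$ is virtually special.
\end{theorem}

\begin{proposition}\label{p:cubes}
Let a hyperbolic group $\Lambda$ act cocompactly on a CAT(0) cube complex $X$, with virtually free quasi-convex hyperplane stabilizers. Suppose that every quasi-convex subgroup fixing a vertex has a free hierarchy. Then $\Lambda$ has a free hierarchy.
\end{proposition}
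\begin{proof}
Each cell stabilizer is quasi-convex and virtually fixes a vertex, so it is virtually special. By Theorem \ref{t:gm}, $\Lambda$ is virtually special, and so its quasi-convex subgroups are separable.

Let $h$ be a hyperplane, with stabilizer $H$. By cocompactness, the elements $\lambda$ such that $\lambda h$ crosses $h$ form finitely many double cosets $H\lambda_iH$, with $\lambda_i\notin H$. Choose a finite index normal subgroup $\Lambda'$ such that $\lambda_i\notin H\Lambda'$ for all $i$. Then no $\Lambda'$-translate of $h$ crosses $h$. The subgroup of $H$ preserving the two sides of $h$ is also separable, so we may assume that $\Lambda'$ does not invert $h$. There are finitely many orbits of hyperplanes, so we may assume both properties for all $h$.

Let $\mc{H}_1,\ldots,\mc{H}_m$ be the $\Lambda'$-orbits of hyperplanes. Delete from $X$ all open cubes meeting a hyperplane of $\mc{H}_1\cup\cdots\cup\mc{H}_j$, and call the components of what remains \emph{$j$-pieces}. A $j$-piece $Z$ is a convex subcomplex on which its stabilizer $\Lambda'_Z$ acts cocompactly. If $j<m$, the hyperplanes of $\mc{H}_{j+1}$ meeting $Z$ are disjoint. Their dual tree splits $\Lambda'_Z$ as a finite graph of groups. The edge groups have the form $\Lambda'_Z\cap\stab(h)$, and the vertex groups are stabilizers of $(j+1)$-pieces.

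By upward induction on $j$, all these groups are quasi-convex. The $m$-pieces are vertices. By downward induction and Lemma \ref{l:graph}, every $\Lambda'_Z$ has a free hierarchy. The only $0$-piece is $X$, so $\Lambda'$ and $\Lambda$ have free hierarchies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:examples}]
It suffices to show that $\Gamma$ has a free hierarchy. Case (4) follows from Lemma \ref{l:graph}, since finitely generated virtually free groups have free hierarchies. In the other cases we apply Proposition \ref{p:cubes} to a proper cocompact action on a cube complex. In case (1) the hyperplanes are convex trees. In cases (2) and (3) we use the cubulations of Wise \cite{wise:sc} and Ollivier--Wise \cite{ow}, whose walls are quasi-convex trees in the Cayley complex. In each case a hyperplane stabilizer is quasi-convex and virtually acts properly and cocompactly on a tree.
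\end{proof}

\section{Walls carried by trees}\label{s:walls}

Fix a hyperbolic group $\Lambda$ and a $\delta$-hyperbolic simplicial Cayley graph $Y$. Write $N_t(A)$ for the full subgraph on the vertices within distance $t$ of $A$. Choose $m_0$ so that attaching discs along all closed paths of length at most $m_0$ makes $Y$ simply connected. A function $\sigma\co\Lambda\to\Z/2$ \emph{cuts} an edge if it takes different values at the two ends. A set of edges is the set cut by some $\sigma$ if and only if every closed path of length at most $m_0$ crosses it an even number of times.

Fix also a finitely generated free group $F$ with a basis. An \emph{$F$-tree} is a nonempty subtree $\tau$ of a copy of the Cayley tree of $F$. We identify $\tau$ with its vertex set. For $z\in\tau$ and $u\in F$, the product $zu$ is a vertex of that copy, which may or may not lie in $\tau$.

\begin{definition}
A \emph{$(\kappa,R)$-wall} is a triple $W=(\tau,\pi,\sigma)$. Here $\tau$ is an $F$-tree, $\pi\co\tau\to\Lambda$ is a $(\kappa,\kappa)$-quasi-isometric embedding, and $\sigma\co\Lambda\to\Z/2$ is a function such that each edge cut by $\sigma$ lies in $N_R(\pi(z))$ for some $z\in\tau$.
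\end{definition}

The group $\Lambda$ acts on walls by left translation. We allow $\tau$ to be finite and $\sigma$ to be constant.

\subsection{Patterns}
Let $(\tau,\pi,b)$ be any triple in which $\tau$ is an $F$-tree, $\pi\co\tau\to\Lambda$ is a map, and $b(z)$ is a set of edges of $N_R(\pi(z))$ for each $z\in\tau$. A wall gives such a triple, with $b(z)$ the set of all cut edges in $N_R(\pi(z))$.

\begin{definition}
The \emph{$r$-pattern} at $z\in\tau$ is the map
\[ P(u)=\bigl(\pi(z)^{-1}\pi(zu),\ \pi(z)^{-1}b(zu)\bigr), \]
with domain $\dom P=\{u\in F\mid |u|\leq r,\ zu\in\tau\}$.
\end{definition}

Patterns are unchanged by translation. For fixed $\kappa$, $R$ and $r$, only finitely many $r$-patterns occur in $(\kappa,R)$-walls.

\begin{lemma}\label{l:agree}
Let $(\tau,\pi,b)$ and $(\tau',\pi',b')$ be triples in which $\pi$ and $\pi'$ are $(\kappa,\kappa)$-quasi-isometric embeddings. Suppose they have the same $r$-pattern at $z$ and $z'$, and that $\pi(z)=\pi'(z')=y$. If $r\geq\kappa(t+R+\kappa)$, then $\pi(\tau)$ and $\pi'(\tau')$ contain the same vertices of $N_t(y)$, and $\bigcup b$ and $\bigcup b'$ contain the same edges of $N_t(y)$.
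\end{lemma}
\begin{proof}
Only vertices of $\tau$ or $\tau'$ with image within $t+R$ of $y$ contribute. They lie within $\kappa(t+R+\kappa)$ of $z$ or $z'$.
\end{proof}

\subsection{Separating connected sets}
Let $W=(\tau,\pi,\sigma)$ be a $(\kappa,R)$-wall, and let $\bar\tau=\tau\cup\partial\tau$. The map $\pi$ extends to a homeomorphism from $\partial\tau$ onto a compact, totally disconnected set $L\subset\partial\Lambda$, the \emph{limit set} of $W$. Geodesics between points close to some $\xi\in\partial\Lambda\smallsetminus L$ miss $N_R(\pi(\tau))$. Hence $\sigma$ extends continuously to $\partial\Lambda\smallsetminus L$. We say that $W$ \emph{separates} $\Sigma\subset\partial\Lambda$ if $\sigma$ is not constant on $\Sigma\smallsetminus L$.

For $x\in\Lambda$, choose $\pr(x)\in\tau$ so that $\pi(\pr(x))$ is a nearest point of $\pi(\tau)$ to $x$. Stability of quasi-geodesics and the usual properties of projections to quasi-convex sets \cite[Chapters 3 and 10]{cdp} give an integer $C\geq R$, depending only on $\delta$, $\kappa$ and $R$, with the following properties.
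\begin{enumerate}
\item[(W1)] Every geodesic with endpoints in $N_R(\pi(\tau))\cup L$ lies in $N_C(\pi(\tau))$.
\item[(W2)] If $d_\tau(\pr(x),\pr(y))>C$, then every geodesic $[x,y]$ passes within $C$ of $\pi(w)$, for each vertex $w$ of $[\pr(x),\pr(y)]$.
\end{enumerate}
For $\xi\in\partial\Lambda$, let $\Pi(\xi)\subset\bar\tau$ be the set of all limit points of $\pr(x_n)$, over all sequences $x_n\to\xi$. It is nonempty, since $\bar\tau$ is compact.

\begin{lemma}\label{l:projection}
If $\xi=\pi(\epsilon)$ for an end $\epsilon$ of $\tau$, then $\Pi(\xi)=\{\epsilon\}$. If $\xi\notin L$, then $\Pi(\xi)$ is a set of vertices of diameter at most $C$.
\end{lemma}
\begin{proof}
Suppose $x_n,y_n\to\xi$, and that $\pr(x_n)\to p$ and $\pr(y_n)\to q$. Suppose $p$ and $q$ are distinct, and are not two vertices within distance $C$. Then for large $n$ the segments $[\pr(x_n),\pr(y_n)]$ have length greater than $C$ and contain a fixed vertex. By (W2), the geodesics $[x_n,y_n]$ all meet a fixed ball, which is impossible. So $\Pi(\xi)$ is either a single end or a set of vertices of diameter at most $C$.

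If $\xi=\pi(\epsilon)$, taking $x_n\in\pi(\tau)$ shows that $\epsilon\in\Pi(\xi)$. Conversely, suppose $x_n\to\xi$ and $\pr(x_n)\to\epsilon$. By (W2), a limit of the geodesics $[1,x_n]$ passes within $C$ of the image of every vertex on the ray $[\pr(1),\epsilon)$. Thus $\xi=\pi(\epsilon)$.
\end{proof}

The next lemma says that a connected set which crosses a wall does so quickly.

\begin{lemma}\label{l:quick}
Suppose $W$ separates a compact connected set $\Sigma\subset\partial\Lambda$. Then there are $z\in\tau$ and $\xi_0,\xi_1\in\Sigma\smallsetminus L$ such that $\sigma(\xi_i)=i$ and both sets $\Pi(\xi_i)$ lie within $3C+1$ of $z$.
\end{lemma}
\begin{proof}
Let $A_i\subset\tau$ be the union of the sets $\Pi(\xi)$ with $\xi\in\Sigma\smallsetminus L$ and $\sigma(\xi)=i$. Choose $a_0\in A_0$ and $a_1\in A_1$ as close together as possible. By Lemma \ref{l:projection}, it suffices to show that $d_\tau(a_0,a_1)\leq 2C+1$, for then we may take $z=a_0$.

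If not, some vertex $w\in[a_0,a_1]$ is more than $C$ from both endpoints. By minimality, no point of $A_0\cup A_1$ is within $C$ of $w$. The set $\bar\tau\smallsetminus\{w\}$ is a finite disjoint union of compact branches $U$. By Lemma \ref{l:projection}, for each $\xi\in\Sigma$ the set $\Pi(\xi)$ lies in a single branch. So the sets
\[ \Sigma_U=\{\xi\in\Sigma\mid\Pi(\xi)\cap U\neq\emptyset\} \]
partition $\Sigma$. They are closed, because the pairs $(\xi,p)$ with $p\in\Pi(\xi)$ form a closed subset of $\partial\Lambda\times\bar\tau$. At least two of them are nonempty, because $a_0$ and $a_1$ lie in different branches. This contradicts the connectedness of $\Sigma$.
\end{proof}

\begin{proposition}\label{p:local}
There is a constant $r_1$, depending only on $\delta$, $\kappa$ and $R$, with the following property. Suppose a $(\kappa,R)$-wall $W=(\tau,\pi,\sigma)$ separates a compact connected set $\Sigma\subset\partial\Lambda$. Then there is a vertex $z\in\tau$ such that, whenever a $(\kappa,R)$-wall $W'$ has the same $r_1$-pattern at some vertex as $W$ has at $z$, some translate of $W'$ separates $\Sigma$.
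\end{proposition}
\begin{proof}
Put $C_1=\kappa(3C+2)$ and $\ell=\lceil C_1\rceil+C+1$, and take $r_1\geq\kappa(\ell+C+R+\kappa)$. Let $z,\xi_0,\xi_1$ be given by Lemma \ref{l:quick}, and let $y=\pi(z)$. Let $\gamma_i$ be a geodesic ray from $y$ to $\xi_i$.

For large $n$ we have $\pr(\gamma_i(n))\in\Pi(\xi_i)$, and so $d(\gamma_i(n),\pi(\tau))\geq n-C_1$. Distance to a set is $1$-lipschitz, so
\begin{equation}\label{escape}
d(\gamma_i(t),\pi(\tau))\geq t-C_1\quad\text{for all }t\geq 0.
\end{equation}
In particular, $\sigma$ cuts no edge of $\gamma_i$ beyond $\gamma_i(\ell)$.

Translate $W'=(\tau',\pi',\sigma')$ so that the given vertex maps to $y$, and let $L'$ be its limit set. Apply Lemma \ref{l:agree} with $t=\ell+C$. Together with \eqref{escape}, it shows that $\gamma_i(\ell)$ is more than $C$ from $\pi'(\tau')$. By (W1) for $W'$, we have $\xi_i\notin L'$, and $\gamma_i$ misses $N_R(\pi'(\tau'))$ beyond $\gamma_i(\ell)$. So $\sigma'$ cuts no edge there either. By Lemma \ref{l:agree} again, $\sigma$ and $\sigma'$ cut the same edges among the first $\ell$ edges of $\gamma_i$. Therefore
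\[ \sigma'(\xi_i)-\sigma'(y)=\sigma(\xi_i)-\sigma(y)\qquad(i=0,1), \]
and $\sigma'(\xi_0)\neq\sigma'(\xi_1)$.
\end{proof}

\section{Random walls and periodic walls}\label{s:periodic}

From now on $\Gamma$, $E$ and $\Lambda$ are as in Theorem \ref{t:technical}, and $c$, $K$ and $f_\omega$ come from the measured embedding. Let $T$ be the Bass--Serre tree, let $e_0$ be an oriented edge with stabilizer $E$, and let $v_0$ be a vertex. Let $F$ be a free subgroup of finite index in $E$. After choosing a basis, we regard each coset $gF\subset\Gamma$ as a copy of the Cayley tree of $F$. These trees are uniformly quasi-isometrically embedded in $\Gamma$.

Replace $\Omega$ by its product with the Bernoulli shift $[0,1]^\Lambda$, and discard an invariant null set. Then each $\omega$ gives distinct real labels to the elements of $\Lambda$, equivariantly. The labels are used only to make choices.

\subsection{The random walls}
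The edge $ge_0$ divides $T$ into two half-trees. Define $\sigma_{\omega,gF}(x)$ to be $0$ if $f_\omega(x)v_0$ lies in the half-tree containing the initial vertex of $ge_0$, and $1$ otherwise.

\begin{lemma}\label{l:near}
There is a constant $D$ such that if $\sigma_{\omega,gF}$ cuts the edge $\{x,x'\}$, then $d(f_\omega(x),gF)\leq D$.
\end{lemma}
\begin{proof}
Put $h=f_\omega(x)$. The edge $h^{-1}ge_0$ lies on a segment $[v_0,kv_0]$ with $|k|\leq K$. There are finitely many such edges and $[E:F]$ is finite, so the coset $h^{-1}gF$ belongs to a fixed finite set.
\end{proof}

Let $\tau_{\omega,gF}$ be the smallest subtree of $gF$ containing every vertex within $D$ of $f_\omega(\Lambda)$. If it is empty, then $\sigma_{\omega,gF}$ is constant. Let $Z_\omega\subset\Gamma$ be the union of these trees over all cosets.

The sets $f_\omega(\Lambda)$ are uniformly quasi-convex, and geodesics of $gF$ are uniform quasi-geodesics of $\Gamma$. So there is a constant $D_1$ such that every $z\in Z_\omega$ is within $D_1$ of $f_\omega(\Lambda)$. Among the finitely many $x\in\Lambda$ with $d(f_\omega(x),z)\leq D_1$, let $\pi_\omega(z)$ be the one with the largest label.

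\begin{lemma}\label{l:random}
There are constants $\kappa_0$ and $R$ such that, whenever $\tau_{\omega,gF}$ is nonempty,
\[ W_{\omega,gF}=(\tau_{\omega,gF},\pi_\omega,\sigma_{\omega,gF}) \]
is a $(\kappa_0,R)$-wall. The sets $\pi_\omega^{-1}(1)$ have uniformly bounded size. For $\lambda\in\Lambda$ and $k=c(\lambda,\omega)$, we have
\[
Z_{\lambda\omega}=kZ_\omega,\qquad
\pi_{\lambda\omega}(kz)=\lambda\pi_\omega(z),\qquad
\sigma_{\lambda\omega,kgF}(\lambda x)=\sigma_{\omega,gF}(x).
\]
\end{lemma}
\begin{proof}
The map $f_\omega\circ\pi_\omega$ is within $D_1$ of the inclusion $\tau_{\omega,gF}\to\Gamma$. Hence $\pi_\omega$ is a uniform quasi-isometric embedding on each tree. Suppose $\{x,x'\}$ is cut. By Lemma \ref{l:near}, some $z\in\tau_{\omega,gF}$ is within $D$ of $f_\omega(x)$, and then $d(\pi_\omega(z),x)\leq K(D+D_1+K)$. This gives $R$. The set $\pi_\omega^{-1}(1)$ lies in the ball of radius $D_1$ about $1\in\Gamma$. The identities follow from \eqref{equivariance}.
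\end{proof}

We call the $W_{\omega,gF}$ \emph{random walls}. All of these objects depend measurably on $\omega$.

\subsection{Closing up}
Call a wall $(\tau,\pi,\sigma)$ \emph{periodic} if $\tau\subset F$ and there are a finitely generated subgroup $H<F$ and a homomorphism $\rho\co H\to\Lambda$ with the following properties: $H$ preserves $\tau$ and acts cocompactly on it; $\pi(hz)=\rho(h)\pi(z)$ for $h\in H$ and $z\in\tau$; and $\rho(H)$ preserves the set of cut edges. The orbit map of $H$ in $\Lambda$ is then a quasi-isometric embedding, so $\rho(H)$ is free and quasi-convex.

The graph in the next proof is built by Bowen's method for finding periodic points in subshifts over free groups \cite{bowen}; see also Kapovich--Nagnibeda \cite{kn}. It matters that $\kappa$ does not depend on $r$.

\begin{proposition}\label{p:closing}
There are constants $\kappa\geq\kappa_0$ and $r_0$ with the following property. For each $r\geq r_0$ there is a finite family of periodic $(\kappa,R)$-walls such that, for almost every $\omega$, every $r$-pattern occurring in some $W_{\omega,gF}$ occurs in a member of the family.
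\end{proposition}
\begin{proof}
By the local-to-global principle for quasi-geodesics \cite[Chapter 3]{cdp}, there are $\kappa\geq\kappa_0$ and $r_0$ such that a discrete path in $Y$ is a $(\kappa,\kappa)$-quasi-geodesic whenever its restrictions to intervals of length at most $r_0$ are $(\kappa_0,\kappa_0)$-quasi-geodesics. Increase $r_0$ so that $r_0\geq\kappa(2R+m_0+\kappa)$, and fix $r\geq r_0$.

For $z\in Z_\omega$, let $P_\omega(z)$ be the $r$-pattern of $W_{\omega,zF}$ at $z$. For patterns $P,P'$ and a basis element $s$ of $F$, define
\begin{align*}
w(P)&=\int\#\{z\in\pi_\omega^{-1}(1)\mid P_\omega(z)=P\}\,d\mu,\\
w_s(P,P')&=\int\#\{z\in\pi_\omega^{-1}(1)\mid zs\in Z_\omega,\ P_\omega(z)=P,\ P_\omega(zs)=P'\}\,d\mu.
\end{align*}
These numbers are finite, and only finitely many are nonzero. Since $\Lambda$ is countable, Lemma \ref{l:random} shows that for almost every $\omega$ all the patterns $P_\omega(z)$ have positive weight. If $s\in\dom P$, write $\lambda(P,s)\in\Lambda$ for the first entry of $P(s)$.

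\begin{claim}\label{cl:gluing}
The weights satisfy
\begin{equation}\label{gluing}
\begin{aligned}
\sum_{P'}w_s(P,P')&=w(P)&&\text{if }s\in\dom P,\\
\sum_{P}w_s(P,P')&=w(P')&&\text{if }s^{-1}\in\dom P'.
\end{aligned}
\end{equation}
Moreover $w_s(P,P')=0$ unless $s\in\dom P$ and $s^{-1}\in\dom P'$.
\end{claim}
\begin{proof}
Only the second equation needs proof. Fix $P$ with $s\in\dom P$, and put $\lambda=\lambda(P,s)$. By Lemma \ref{l:random}, the map $z\mapsto c(\lambda^{-1},\omega)zs$ is a bijection from the set counted by $w_s(P,P')$ at $\omega$ onto the set
\[
\{z'\in\pi_{\omega'}^{-1}(1)\mid z's^{-1}\in Z_{\omega'},\ P_{\omega'}(z's^{-1})=P,\ P_{\omega'}(z')=P'\},
\]
where $\omega'=\lambda^{-1}\omega$. Since $\mu$ is invariant, $w_s(P,P')$ is the average size of this set. Now sum over $P$.
\end{proof}

Regard \eqref{gluing} as a finite homogeneous linear system whose unknowns correspond to the nonzero weights. It has integer coefficients and a positive real solution. So it has a solution $n(P)$, $n_s(P,P')$ in positive integers.

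Build a finite graph $\Theta$ with $n(P)$ vertices of \emph{type} $P$, and with $n_s(P,P')$ directed edges labelled $s$ from vertices of type $P$ to vertices of type $P'$. By \eqref{gluing} we can attach the edges so that a vertex of type $P$ has one outgoing $s$-edge if $s\in\dom P$, one incoming $s$-edge if $s^{-1}\in\dom P$, and no other $s$-edges.

Fix a component of $\Theta$ and a base vertex in it. Its universal cover is the subtree $\tau\subset F$ of reduced words which can be read from the base vertex. The deck group is a finitely generated subgroup $H<F$. Write $P_z$ for the type of $z\in\tau$. Define $\pi\co\tau\to\Lambda$ by
\[ \pi(1)=1,\qquad \pi(zs)=\pi(z)\lambda(P_z,s), \]
where $s$ is a basis element and $z,zs\in\tau$. Define $b(z)$ to be the translate by $\pi(z)$ of the second entry of $P_z(1)$. Then $\rho=\pi|_H$ is a homomorphism, and $\pi$ and $b$ are $\rho$-equivariant.

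\begin{claim}\label{cl:pattern}
The $r$-pattern of $(\tau,\pi,b)$ at $z$ is $P_z$.
\end{claim}
\begin{proof}
Let $t$ be a basis element or the inverse of one. By construction, $zt\in\tau$ if and only if $t\in\dom P_z$. In that case $P_z$ and $P_{zt}$ occur at two vertices of a random wall which differ by $t$. It follows that the first entry of $P_z(t)$ is $\pi(z)^{-1}\pi(zt)$. It also follows that, for a reduced word $tu$ of length at most $r$, we have $tu\in\dom P_z$ if and only if $u\in\dom P_{zt}$, and then
\[ P_z(tu)=\pi(z)^{-1}\pi(zt)\cdot P_{zt}(u). \]
The actual patterns of $(\tau,\pi,b)$ satisfy the same recursion, and they agree with the types at $u=1$. The claim follows by induction on word length, for all $z$ at once.
\end{proof}

By Claim \ref{cl:pattern}, $\pi$ is a $(\kappa_0,\kappa_0)$-quasi-isometric embedding on every segment of length at most $r$. So it is a $(\kappa,\kappa)$-quasi-isometric embedding on $\tau$.

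Let $B=\bigcup_z b(z)$. A closed path of length at most $m_0$ which uses an edge of $B$ lies in $N_{R+m_0}(\pi(z))$ for some $z$. By Claim \ref{cl:pattern} and Lemma \ref{l:agree}, $B$ agrees on this ball with the set of edges cut by a translate of a random wall. So the path crosses $B$ an even number of times. Hence $B$ is the set of edges cut by some $\sigma\co\Lambda\to\Z/2$. The same comparison shows that $b(z)$ consists of all the edges of $B$ in $N_R(\pi(z))$.

Thus $(\tau,\pi,\sigma)$ is a periodic $(\kappa,R)$-wall whose patterns are the types occurring in the chosen component. Taking one wall for each component of $\Theta$ gives the required family.
\end{proof}

\section{Proof of Theorem \ref{t:technical}}\label{s:proof}

Let $\kappa$ and $r_0$ be given by Proposition \ref{p:closing}. Let $r_1$ be given by Proposition \ref{p:local} for this $\kappa$ and $R$. Apply Proposition \ref{p:closing} with $r\geq\max\{r_0,r_1\}$, and discard the exceptional values of $\omega$, which form an invariant null set.

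Let $\mc{W}$ be the set of translates of those walls in the resulting family whose function $\sigma$ is not constant. Each member of $\mc{W}$ partitions $\Lambda$ into two nonempty sets. By periodicity, only finitely many of these partitions come from a wall whose set $\pi(\tau)$ meets a given ball. In particular, any two elements of $\Lambda$ are separated by finitely many of the partitions.

Let $X$ be the CAT(0) cube complex dual to this set of partitions \cite{sageev,cn}. The group $\Lambda$ acts on $X$. Hyperplanes correspond to partitions, and two hyperplanes cross when all four intersections of their sides in $\Lambda$ are nonempty. There is a vertex $o$ such that $d(xo,yo)$ is the number of partitions separating $x$ from $y$.

\subsection{The action is cocompact}
The following argument is Sageev's \cite{sageev}.

\begin{lemma}\label{l:cocompact}
The action of $\Lambda$ on $X$ is cocompact, and hyperplane stabilizers are virtually free and quasi-convex.
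\end{lemma}
\begin{proof}
The stabilizer of the partition given by a periodic wall is the stabilizer of its set of cut edges. This set is nonempty and consists of finitely many $\rho(H)$-orbits. Edges of $Y$ have finite stabilizers, so $\rho(H)$ has finite index in the stabilizer of the partition. This proves the second statement.

For $W=(\tau,\pi,\sigma)\in\mc{W}$, put $N(W)=N_{R+2\kappa}(\pi(\tau))$. This graph is connected and uniformly quasi-convex, and it contains every cut edge. Suppose that $N(W)$ and $N(W')$ are disjoint. Then $\sigma$ is constant on $N(W')$ and $\sigma'$ is constant on $N(W)$; say both constants are $0$. The set $\{\sigma=\sigma'=1\}$ misses $N(W)\cup N(W')$, so no edge joins it to its complement. Hence it is empty, and the two hyperplanes do not cross.

So a finite family of pairwise crossing hyperplanes gives pairwise intersecting sets $N(W)$. By the coarse Helly property of quasi-convex sets \cite{cdv}, these sets all meet a single ball of uniformly bounded radius. There are therefore finitely many orbits of such families. It follows that $X$ is finite dimensional. A maximal cube is determined by its hyperplanes, so there are finitely many orbits of cubes.
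\end{proof}

\subsection{Keeping one-ended subgroups on one side}
Let $V<\Lambda$ be a one-ended quasi-convex subgroup which fixes a vertex of $X$. Its boundary $\partial V\subset\partial\Lambda$ is compact and connected, and has more than one point. As in \cite{bw}, separation at infinity forces unbounded orbits.

\begin{proposition}\label{p:oneside}
No random wall separates $\partial V$.
\end{proposition}
\begin{proof}
Suppose one does. By Propositions \ref{p:local} and \ref{p:closing}, some $W=(\tau,\pi,\sigma)\in\mc{W}$ separates $\partial V$. Let $L$ be its limit set. The two sides of $W$ meet $\partial V\smallsetminus L$ in nonempty open subsets of $\partial V$. Pairs of fixed points of infinite order elements are dense in $\partial V\times\partial V$. So there is $v\in V$ whose fixed points $v^+$ and $v^-$ lie outside $L$, on opposite sides of $W$.

Choose $N$ so that $\sigma(v^{\pm n})=\sigma(v^\pm)$ for all $n\geq N$. Then $v^jW$ separates $v^{-n}$ from $v^n$ whenever $|j|\leq n-N$. These walls give distinct partitions. Otherwise a nontrivial power of $v$ would preserve the set of edges cut by $\sigma$, which would force $v^+\in L$. Hence $d(v^{-n}o,v^no)\to\infty$. This is impossible, since $V$ has bounded orbits in $X$.
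\end{proof}

\subsection{Finding a vertex of $T$}
Fix $\omega$. A finite union of compact totally disconnected subsets of $\partial\Lambda$ is totally disconnected. So for any finitely many random walls, some $\xi\in\partial V$ lies outside all of their limit sets.

By Proposition \ref{p:oneside}, each $\sigma_{\omega,gF}$ therefore takes a single value on the points of $\partial V$ outside the limit set. This value selects one of the two half-trees determined by the edge $e=ge_0$. (If $\tau_{\omega,gF}$ is empty, we use the constant value of $\sigma_{\omega,gF}$.)

Given finitely many cosets, choose $\xi$ as above and $x\in\Lambda$ close to $\xi$. Then $f_\omega(x)v_0$ lies in all of the selected half-trees. In particular the selected half-tree depends only on $\omega$ and $e$, and we call it $T_\omega(e)$. Any two of the half-trees $T_\omega(e)$ intersect. Since $V$ preserves $\partial V$, Lemma \ref{l:random} gives
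\begin{equation}\label{halftrees}
T_{\lambda\omega}\bigl(c(\lambda,\omega)e\bigr)=c(\lambda,\omega)T_\omega(e)\qquad(\lambda\in V).
\end{equation}

\begin{lemma}\label{l:vertex}
The half-trees $T_\omega(e)$ have exactly one vertex $v(\omega)$ in common. The map $\omega\mapsto v(\omega)$ takes finitely many values.
\end{lemma}
\begin{proof}
Fix distinct points $\xi,\eta\in\partial V$, and geodesic rays from $1$ to each of them. Call an edge $e=ge_0$ \emph{reversed} if $v_0=f_\omega(1)v_0$ does not lie in $T_\omega(e)$. Then $\sigma_{\omega,gF}$ is not constant, so we have a wall $W_{\omega,gF}=(\tau,\pi,\sigma)$, with limit set $L$. Moreover $\sigma(1)$ differs from the value of $\sigma$ on $\partial V\smallsetminus L$. So each of the two rays either meets $N_R(\pi(\tau))$ or ends in $L$.

Hence there is a geodesic with endpoints in $N_R(\pi(\tau))\cup L$, one on each closed ray. Its distance from $1$ is bounded in terms of $\delta$ and the Gromov product $(\xi|\eta)_1$. By (W1), there is $z\in\tau$ with $|\pi(z)|\leq D_2$, where $D_2$ is independent of $\omega$ and $e$. Then $e=ze_0$ and $|z|\leq KD_2+D_1$. So all reversed edges belong to a finite set which does not depend on $\omega$.

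The selected half-trees intersect pairwise. So the half-trees of any two reversed edges are nested, and any edge between $v_0$ and a reversed edge is reversed. The reversed edges therefore form a segment $[v_0,v(\omega)]$, possibly of length zero. Its endpoint $v(\omega)$ is the only vertex lying in every $T_\omega(e)$.
\end{proof}

\subsection{The proof of Theorem \ref{t:technical}}
Lemma \ref{l:cocompact} gives cocompactness and conclusion (1). For conclusion (2), let $V$ be as above. The map $v(\omega)$ is measurable, and by \eqref{halftrees} it satisfies
\[ v(\lambda\omega)=c(\lambda,\omega)v(\omega)\qquad(\lambda\in V). \]
So there is a vertex $a$ of $T$ such that the $V$-invariant set $\Omega'=\{\omega\mid v(\omega)\in\Gamma a\}$ has positive measure. Let $A=\stab(a)$, which we may take to be a vertex group of the splitting. By Lemma \ref{l:vertex}, there is a measurable map $k\co\Omega'\to\Gamma$ with finite image such that $v(\omega)=k(\omega)a$. Define
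\[ c'(\lambda,\omega)=k(\lambda\omega)^{-1}c(\lambda,\omega)k(\omega)\qquad(\lambda\in V,\ \omega\in\Omega'). \]
This is a cocycle with values in $A$, and $|c'(\lambda,\omega)|$ differs from $|c(\lambda,\omega)|$ by a bounded amount. The inclusions $V<\Lambda$ and $A<\Gamma$ are quasi-isometric embeddings. After normalizing the measure on $\Omega'$, the cocycle $c'$ is therefore a measured embedding of $V$ in $A$. \qed

\section{Conclusion}\label{s:conclusion}

Our two hypotheses play different roles. Virtual freeness of the edge groups means that walls are carried by trees. There are then no cycles to close, and the linear equations \eqref{gluing} are the only obstruction to making the walls periodic. Removing this hypothesis would be a considerable step. Every $\mathbb{H}^n$ is a model geometry for some virtually special group \cite{bhw}, so the corresponding statement for arbitrary quasi-convex edge groups would cubulate all closed hyperbolic manifolds.

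The invariant measure is what provides a positive solution of \eqref{gluing}. A quasi-isometry $\Lambda\to\Gamma$ also gives a compact space $\Omega$ of maps $f_\omega$ satisfying \eqref{equivariance}, and hence a family of walls in $\Lambda$, but $\Lambda$ need not preserve a probability measure on $\Omega$. We have not found a substitute for the measure, and we leave the following open.

\begin{conjecture}
A finitely generated group which is quasi-isometric to a group with a free hierarchy has a free hierarchy.
\end{conjecture}

This would imply that every group quasi-isometric to a $C'(1/6)$ group is linear, and that no infinite group with property (T) is quasi-isometric to one.

\end{document}
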